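\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\far}{\mathsf{far}}
\newcommand{\negl}{\mathsf{negl}}
\newcommand{\score}{\mathsf{score}}
\newcommand{\eps}{\varepsilon}
\setlist{nosep}

\title{Two-Vertex Connectivity: $6/5$ in All Graphs,\\ and Better-Than-$6/5$ in Bounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The 2-Vertex-Connected Spanning Subgraph problem (2VCSS) asks for a smallest set of edges that keeps a graph connected after any one vertex is deleted. It and its edge version, 2ECSS, are the basic problems of survivable network design. The best known approximation ratios are $9/7+\eps$ for 2VCSS and $59/48+\eps$ for 2ECSS. Both come from repairing a 2-edge cover without short cycles.

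We give a deterministic $(6/5+\eps)$-approximation for 2VCSS in arbitrary graphs. In graphs of bounded degree we obtain $13/11+\eps<1.182$, and the same ratio follows for 2ECSS in subcubic graphs. Our algorithm is a local search and computes no 2-edge cover. The analysis cuts a local optimum into small regions along its 2-vertex cuts. It then bounds the excess over the optimum twice: by the optimal edges that join different regions, and by the remaining optimal edges. The two bounds add up.
\end{abstract}

\section{Introduction}

A network survives the failure of any one node if it is 2-vertex-connected (2VC). Given a 2VC graph, the goal in 2VCSS is to find a 2VC spanning subgraph with as few edges as possible. Protecting against the failure of one edge instead gives 2ECSS. Both problems contain the Hamiltonian cycle problem and are APX-hard~\cite{CL99}.

For 2ECSS, the ratio $4/3$~\cite{SV14} was improved in a quick series of papers to $5/4$~\cite{BGG25}. Hommelsheim, Lindermayr, and Liu~\cite{HLL26} then went slightly below $5/4$. For 2VCSS, the ratio moved from $5/3$~\cite{KV94} through $3/2$~\cite{GVS93,CT00}, $10/7$~\cite{HV17}, and $4/3$~\cite{BGJ23} to $21/16+\eps$~\cite{JKN26}. Most recently, Noguchi and Terao~\cite{NT26} gave a PTAS for 2-edge covers without triangles and squares. Combined with work of Jabal Ameli~\cite{Jab26}, it yields $59/48+\eps>1.229$ for 2ECSS and $9/7+\eps>1.285$ for 2VCSS.

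The recent algorithms compute a 2-edge cover, cover its bridges, and glue its components. This approach has two limits. First, its reductions contract subgraphs, which does not preserve vertex connectivity, so 2VCSS has lagged behind 2ECSS. Second, excluding 5-cycles is NP-hard~\cite{CP80}, and buying one edge for each 5-cycle already costs a factor of $6/5$. We reach this value for the vertex version.

\begin{theorem}\label{thm:main}
For every $\eps>0$, there is a deterministic polynomial-time $(6/5+\eps)$-approximation algorithm for 2VCSS.
\end{theorem}

In bounded degree we go below it.

\begin{theorem}\label{thm:bounded}
For every $\eps>0$ and every fixed $\Delta$, there is a deterministic polynomial-time $(13/11+\eps)$-approximation algorithm for 2VCSS in graphs of maximum degree at most $\Delta$.
\end{theorem}

A 2-edge-connected graph of maximum degree three has no cut vertex, so the two problems coincide in such graphs.

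\begin{corollary}
For every $\eps>0$, 2ECSS has a $(13/11+\eps)$-approximation in simple subcubic graphs.
\end{corollary}

We do not improve the ratio for 2ECSS in general graphs. Our proofs have three main ingredients.
\begin{itemize}
\item \textbf{Freezing.} The algorithm only enforces connectivity for small vertex sets. This lets us move a local optimum towards an optimal solution, at no cost, until almost nothing can move.
\item \textbf{Two disjoint budgets.} Let $g$ be the excess of the frozen solution over the optimum. Up to small errors, at least $g$ optimal edges join different regions, and at least $4g$ do not. In bounded degree the second bound improves to $9g/2$.
\item \textbf{Anchored chains.} Some moves are blocked at cut vertices of high degree. We pay for them with a separate induction, which is what makes unbounded degrees possible.
\end{itemize}

\subsection{Related Work}

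The freezing step follows Noguchi and Terao~\cite{NT26}. They apply neutral exchanges towards the optimum in parallel rounds and trace an improvement back to the initial solution. We adapt their argument from 2-matchings to connectivity constraints and to unbounded degrees. Local search was used earlier for $(1,2)$-TSP~\cite{BK06} and for triangle-free 2-matchings~\cite{BGJ26}. Our exchanges are variants of P\'osa's rotations~\cite{Pos76}. Splitting an instance at a small vertex cut with two large sides, and credit schemes, are standard in this area; see~\cite{BGG25,HLL26}.

For 2ECSS in subcubic graphs, Boyd, Fu, and Sun~\cite{BFS16} obtained $5/4$. A bound of $7/6$ is known for the smaller class of 3-edge-connected cubic graphs~\cite{Leg17}.

\subsection{Preliminaries}

The input $G=(V,E)$ is simple and 2VC, and $n=|V|$. We identify spanning subgraphs with their edge sets. For $S\subseteq V$, let $N_H(S)$ be the set of vertices outside $S$ with an $H$-neighbor in $S$. Let $H(S)$ be the set of edges of $H$ with at least one end in $S$. A \emph{leaf} of $H$ is a maximal 2VC subgraph that contains exactly one cut vertex of $H$.

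Fix an optimal solution $H^*$, with degrees $\deg^*$, and let $\opt=|H^*|$. Then $n\le\opt\le 2n$. With respect to a subgraph $H$, an edge is \emph{red} if it lies in $H\setminus H^*$, \emph{blue} if it lies in $H^*\setminus H$, and \emph{black} if it lies in $H\cap H^*$.

We use constants
\[
q\ll K\ll M\ll R\ll D\ll C,\qquad L=\lceil\sqrt K\,\rceil .
\]
Each constant in the chain is sufficiently large in terms of $\eps$, the earlier constants, and, for Theorem~\ref{thm:bounded}, $\Delta$. A quantity is \emph{negligible}, written $\negl$, if it is at most $\eta n$ for some $\eta$ that this choice makes arbitrarily small. Instances with $n\le C$ are solved by enumeration.

\section{Overview of Our Approach}

\subsection{Local Search}

\begin{definition}[locally feasible]
A nonempty set $S\subseteq V$ is \emph{violated} in $H$ if $|S|\le K$ and $|N_H(S)|\le1$, or if $|S|\le M$ and $N_H(S)=\emptyset$. We call $H$ \emph{locally feasible} if no set is violated.
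\end{definition}

Every violated set contains a connected violated set, and adding edges preserves local feasibility. A locally feasible graph has at most $n/M$ components. Each of its leaves has more than $K$ vertices besides the cut vertex, so there are at most $n/K$ leaves.

The algorithm starts with an edge-minimal 2VC spanning subgraph $H$, which has at most $2n$ edges. While there is a locally feasible $H'$ with $|H'|<|H|$ and $|H\triangle H'|\le C$, it replaces $H$ by $H'$. This takes polynomial time. Let $H_0$ be the result, and let $d(G)$ be the sum of the $\lfloor n/K\rfloor$ largest degrees of $G$.

\begin{lemma}\label{lem:local}
We have $|H_0|\le\frac65\opt+\negl$, and also $|H_0|\le\frac{13}{11}\opt+O(d(G))+\negl$.
\end{lemma}

Either $H_0$ can be made 2VC with a negligible number of edges, or it reveals a small vertex cut at which we can split $G$. Appendix~\ref{app} shows this and derives Theorems~\ref{thm:main} and~\ref{thm:bounded} from Lemma~\ref{lem:local}.

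\subsection{Regions and Chains}\label{sec:decomp}

Let $H$ be locally feasible. We decompose it in two ways.

\paragraph{Regions.}
Start with $Z_0=\emptyset$. While some connected set $S\subseteq V\setminus Z_0$ has $|N_H(S)|\le2$ and $|S|>R$, choose an inclusion-minimal one. Add $N_H(S)$ and one vertex of $S$ to $Z_0$. A later set is disjoint from $S$ or is a proper subset of it, and minimality excludes the latter. Hence $|Z_0|\le 3n/R$.

A \emph{region} is a maximal connected set $A\subseteq V\setminus Z_0$ with $|N_H(A)|\le2$. It has at most $R$ vertices. Distinct regions are disjoint and nonadjacent in $H$. Otherwise each would contain a neighbor of the other, and their union would have at most two neighbors. An edge of $H^*$ is \emph{far} if it joins two distinct regions, and $\far$ denotes the number of far edges.

\paragraph{Roots.}
Let $Z$ consist of $Z_0$ and four vertices from each component of $H$. Consider a leaf $Y$ with cut vertex $c$ such that $Y-c$ avoids $Z$. We call $Y$ \emph{anchored} and $c$ its \emph{anchor}, and we fix an edge $cx$ of $Y$. The \emph{roots} are the vertices of $Z$ and all these vertices $c$ and $x$. There are $O(n/K)$ roots.

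Let $H^+$ be $H$ together with a clique on the roots. After deleting any one vertex of $H$, every component still contains a root. So $H^+$ is 2VC. The added edges have no color.

\paragraph{Chains.}
Take the decomposition of $H^+$ into triconnected components, that is, its SPQR tree~\cite{Tut66,DT96}. Root it at the rigid node that contains the clique. Each series node defines a \emph{chain}. We use the following standard properties.
\begin{enumerate}[label=(P\arabic*)]
\item A chain $P$ has two \emph{poles} $z,z'$ and a connected \emph{interior} $U$. The interior contains no root, $N_H(U)=\{z,z'\}$, and $H^+-U$ is 2VC. The edges in $H(U)$ form a series of at least two \emph{links} from $z$ to $z'$. A link is a single edge or a 2VC subgraph, called a \emph{block}. Consecutive links share one vertex, called a \emph{joint}.
\item Every edge of $H$ is a link of exactly one chain or is \emph{loose}. Deleting a loose edge leaves $H^+$ 2VC. Two edges that form an edge cut of $H^+$ are links of the same chain. Every vertex is a joint of exactly one chain or is \emph{free}. Roots are free.
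\item The edges of a block are partitioned into loose edges and chains, called its \emph{children}. At least two of these parts meet each of the two ends of the block. A pole of a child is an end of the block or a free vertex.
\item The interiors form a laminar family. A chain that has a pole in the interior of $P$ lies in a block of $P$. A vertex of degree $d$ is a pole of at most $2d$ chains.
\end{enumerate}
The interior of every chain lies in a region. A chain is \emph{anchored} if it lies in an anchored leaf and the anchor of that leaf is one of its poles.

\subsection{Frozen Solutions}

A \emph{move} exchanges at most three edges of one chain for blue edges, and it increases a weighted agreement with $H^*$. A chain is \emph{stuck} if it is not exceptional and admits no move. Section~\ref{sec:freeze} gives the precise definitions and proves the following for any weights $w\colon H^*\to\{3L,\dots,4L\}$.

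\begin{lemma}\label{lem:frozen}
There is a locally feasible $H$ with $|H|=|H_0|$ such that
\begin{enumerate}[label=(\alph*)]
\item the number of loose edges and the number of chains that are not stuck are negligible, and
\item $|H|-\opt\le\far+\negl$.
\end{enumerate}
\end{lemma}

We call such an $H$ \emph{frozen}. The idea behind (b) is that local search could replace $H$ by $H^*$ on any one region. Summing over the regions counts only the far edges twice.

\subsection{Credits (Proof of Lemma~\ref{lem:local})}

A red edge at the end of a stuck chain forces several optimal edges to stay inside that chain (Section~\ref{sec:stuck}). In Section~\ref{sec:credit} we turn this into the next two bounds. Each uses its own weights $w$.

\begin{lemma}\label{lem:general}
For suitable weights, every frozen $H$ satisfies $4(|H|-\opt)\le\opt-\far+\negl$.
\end{lemma}

\begin{lemma}\label{lem:bounded}
For suitable weights, every frozen $H$ satisfies $\frac92(|H|-\opt)\le\opt-\far+O(d(G))+\negl$.
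\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Adding Lemma~\ref{lem:frozen}(b) to Lemma~\ref{lem:general} gives $5(|H_0|-\opt)\le\opt+\negl$. Adding it to Lemma~\ref{lem:bounded} gives $\frac{11}2(|H_0|-\opt)\le\opt+O(d(G))+\negl$.
\end{proof}

\subsection{Conclusion}

Local search approximates 2VCSS within $6/5+\eps$, and within $13/11+\eps$ in bounded degree. The constants in the running time are very large, and we made no attempt to reduce them. Two questions remain. Anchored chains are the only reason why Theorem~\ref{thm:bounded} needs a degree bound, so $13/11$ may hold in general. Our analysis also relies on the absence of small pieces that hang at a cut vertex. Handling such pieces is the obstacle to extending it to 2ECSS in all graphs.

\section{Freezing a Local Optimum}\label{sec:freeze}

This section proves Lemma~\ref{lem:frozen}. We first protect the vertices of high degree.

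\begin{lemma}\label{lem:cert}
Let $J$ be locally feasible and $v\in V$. There is a set of at most $M+K^2$ edges of $J$, called a \emph{certificate} for $v$, such that no graph containing it has a violated set containing $v$.
\end{lemma}

\begin{proof}
Take a tree in $J$ with $M+1$ vertices that contains $v$, and a subtree $T$ with $K+1$ vertices that contains $v$. For each $y\in T-v$, add a tree in $J-y$ with $K+1$ vertices that contains $v$. These trees exist by local feasibility. A set that contains $v$ and has no neighbor contains the first tree. If it has a single neighbor $y$, it contains $T$ or the tree chosen for $y$.
\end{proof}

Let $\Gamma=H_0\cup H^*$. At most $8n/D$ vertices have degree more than $D$ in $\Gamma$. Let $F\subseteq H_0$ be the union of certificates for them, so $|F|$ is negligible. From now on, $F\subseteq H\subseteq\Gamma$.

\subsection{Moves}

An edge of $H$ is \emph{protected} if it lies in $F$, is a bridge of $H$, or is the fixed edge $cx$ of an anchored leaf. A vertex is \emph{close} if it is joined to $Z$ by a path in $H$ with at most $K$ vertices, all of degree at most $K+3$.

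A loose edge is \emph{exceptional} if it is protected or has a close end. A chain is \emph{exceptional} if one of its links is a protected edge, one of its poles is close, or its interior is $Y-c-x$ for an anchored leaf $Y$.

The number of exceptional edges and chains is negligible. Indeed, there are at most $K^{O(K)}|Z|$ close vertices, and $|Z|=O(n/M)$. Each bridge splits the roots of its component into two nonempty parts, and only $O(n/K)$ different splits occur. Two bridges with the same split form an edge cut of $H^+$, so they belong to the same chain.

\begin{definition}[move]
Let $P$ be a nonexceptional chain with interior $U$. Let $z'$ be a pole of $P$ that is not its anchor. A \emph{move keeping $z'$} deletes at most three links that are edges and adds equally many blue edges, so that
\begin{enumerate}[label=(\roman*)]
\item the edges meeting $U$ again form a series of links through all of $U$, from $z'$ to a vertex outside $U\cup\{z'\}$, in which each block is entered and left at different vertices, and
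\item $w(H\cap H^*)$ increases.
\end{enumerate}
\end{definition}

Condition (ii) holds automatically if a red edge is deleted, because $3Lj>4L(j-1)$ for $j\le3$.

\begin{lemma}\label{lem:valid}
Applying a move, or deleting a nonexceptional loose edge, keeps $H$ locally feasible and keeps $F\subseteq H$.
\end{lemma}

\begin{proof}
No protected edge is deleted. Consider a move on $P$ that produces $H'$, and suppose that $H'$ has a connected violated set $S$. No link of $P$ is a bridge, so no component has shrunk. Hence $|S|\le K$ and $N_{H'}(S)\subseteq\{y\}$ for some vertex $y$. By (P1) and (i), $H'$ together with the clique is 2VC. So $S$ contains a root.

Suppose that $S$ meets $Z$. The component of $H[S\setminus U]$ containing this root also contains a pole, as it would otherwise be violated in $H$. The vertices of $S$ have degree at most $K$ in $H'$, and so at most $K+3$ in $H$. Thus the pole is close, a contradiction.

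So $S$ contains the vertex $c$ or $x$ of an anchored leaf $Y$. If no edge of $Y$ was deleted, then $S\supseteq Y-y$, which is too large. Otherwise $U\subsetneq Y-c-x$. In $H^+-U$, every vertex of $Y-U-c-x$ has two paths to distinct roots that share only their first vertex. These paths reach $c$ and $x$ inside $Y-U$. Since $cx\in H$, the graph $Y-U$ is 2VC, and $S\supseteq Y-U-y$.

If $y\notin U\cup\{z'\}$, then $S$ contains $z'$ and $U$, so again $S\supseteq Y-y$. If $y\in U\cup\{z'\}$, then $y\ne c$. In that case $S$ contains $c$ and a component of $H-c$ that avoids $Y$, and this component has more than $K$ vertices. Both cases are contradictions.

For a loose edge $e$ the argument is the same, with the ends of $e$ in place of the poles. If $e$ lies in $Y$, then $Y-e$ is 2VC, and $S\supseteq Y-y$ follows at once.
\end{proof}

\subsection{Replacing a Region}

\begin{lemma}\label{lem:region}
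There are numbers $\ell_A$, one for each region $A$, whose sum is negligible, and such that the following holds. If $|H(A)|>|H^*(A)|+\ell_A$, then changing at most $2(R+2)^2$ edges turns $H$ into a smaller locally feasible graph $H'$ with $F\subseteq H'\subseteq\Gamma$.
\end{lemma}

\begin{proof}
Replace $H(A)\setminus F$ by $H^*(A)$, and suppose that the result has a violated set $S$. As $H^*$ is 2VC, $S\not\subseteq A$. Every component of $H[S\setminus A]$ meets $N_H(A)$, as it would otherwise be violated in $H$. So $S\cup A$ is connected in $H$ and has at most two neighbors. By the maximality of $A$, the set $S$ meets $Z_0$.

Therefore $H$ has a path from $Z_0$ to $N_H(A)$ with at most $M$ vertices, each of which has at most $M$ neighbors outside $A$. At most $M^{O(M)}|Z_0|$ regions admit such a path. For these regions, we also add certificates from $H^*$ for the at most two vertices of $N_H(A)$. Then no violated set remains.

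Let $\ell_A$ be $|F\cap H(A)|$ plus the number of added certificate edges. The sum of these numbers is negligible because $R\gg M$. The bound on the number of changes follows from $|H(A)|\le(R+2)^2$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:frozen}}

\begin{proof}
Call a set \emph{relevant} if it is connected in $\Gamma$, has at most $M$ vertices, and contains no vertex of $\Gamma$-degree more than $D$. A graph between $F$ and $\Gamma$ is locally feasible if and only if no relevant set is violated. Whether a set is violated depends only on the edges that meet it. Two changes \emph{conflict} if they modify the same edge, or if they modify edges that meet the same relevant set.

Starting from $H_0$, we proceed in rounds and recompute the decomposition each time. Suppose that at least $n/K$ chains admit a move, and fix one move for each of them. A vertex lies in at most $R$ interiors, so an edge is modified by at most $2R$ of these moves. Hence each move conflicts with a bounded number of others. Here and below, ``bounded'' means bounded in terms of the constants up to $D$.

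Apply a maximal conflict-free subset of the moves. Each relevant set is affected by at most one of them, so the result is locally feasible by Lemma~\ref{lem:valid}. The size is unchanged, and $w(H\cap H^*)$ grows by at least $n$ divided by a bounded number. As $w(H^*)\le8Ln$, the process stops after a bounded number of rounds. Let $H$ be the final graph. Only a negligible number of its chains are not stuck.

We claim that no change of at most $2(R+2)^2$ edges turns $H$ into a smaller locally feasible graph between $F$ and $\Gamma$. Suppose that there is such a change, and regard it as one last round. Go through the rounds backwards, starting with this change, and select every move that conflicts with a change already selected. The number of selected changes is bounded.

Apply only the selected changes to $H_0$, in their original order. For a relevant set $S$, consider the last selected change that modifies an edge meeting $S$. All earlier moves that modify such an edge were selected as well. So the edges meeting $S$ are the same as after that round of the full process, and $S$ is not violated. If no selected change affects $S$, its edges are those of $H_0$. Likewise, all earlier modifications of an edge used by a selected change were selected, so the size drops. For $C$ large enough, this contradicts the local optimality of $H_0$.

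By the claim and Lemma~\ref{lem:valid}, every loose edge of $H$ is exceptional. This proves (a). By the claim and Lemma~\ref{lem:region}, $|H(A)|\le|H^*(A)|+\ell_A$ for every region $A$. Sum this over all regions. An edge of $H$ that meets no region is loose, and an edge of $H^*$ is counted twice only if it is far. This proves (b).
\end{proof}

\section{Stuck Chains}\label{sec:stuck}

Let $H$ be frozen. A vertex is \emph{light} if it has degree two in $H^+$, and is a \emph{branch vertex} otherwise. A light vertex is a joint between two edges. A branch joint either lies between two blocks, and is then called \emph{double}, or lies between a block and an edge, called its \emph{home edge}. An \emph{end edge} of a chain is a link that is an edge and contains a pole.

An \emph{inner edge} of a chain $P$ is an edge of $H^*$ that joins a vertex of $U$ to a vertex of $U\cup\{z,z'\}$, is not an end edge of $P$, and does not have both ends in one block of $P$. By (P4), an edge is an inner edge of at most one chain. No inner edge is far. The chain $P$ also receives the following \emph{tokens}:
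\begin{enumerate}[label=(T\arabic*)]
\item one for each branch joint $y$ and each blue edge from $y$ to a vertex outside the blocks of $P$ that contain $y$;
\item one for each blue inner edge at a pole, unless $P$ is anchored and its link at this pole is an edge;
\item one for each branch joint with a black home edge;
\item two for each double joint;
\item two for each light joint $v$ with $\deg^*(v)\ge3$.
\end{enumerate}
A blue edge produces at most one token at each of its ends. Let $\score(P)$ be the number of inner edges of $P$ plus the number of its tokens.

\begin{lemma}\label{lem:score}
Let $P$ be a stuck chain with a red end edge at $z$, and suppose that $z'$ is not its anchor.
\begin{enumerate}[label=(\alph*)]
\item $\score(P)\ge3$, even without the tokens (T5).
\item If $P$ has no tokens and its link at $z'$ is a red edge or a block, then $\score(P)\ge4$.
\item If $P$ is not anchored and its link at $z'$ is a red edge, then $\score(P)\ge5$.
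\end{enumerate}
\end{lemma}

\begin{proof}
The \emph{beads} $X_1,\dots,X_s$ of $P$ are its light joints and the vertex sets of its blocks, in order from $z$ to $z'$. For a block $X$, let $X^-$ be $X$ without its last vertex, and let $X^+$ be $X$ without its first vertex. For a light bead, let $X^-=X^+=X$.

An \emph{exit} is an edge of $H^*$ from $U$ to $V\setminus(U\cup\{z'\})$. A \emph{leak} is an edge of $H^*$ from $U$ to $V\setminus(U\cup\{z,z'\})$. Since $P$ is stuck, the following hold.
\begin{enumerate}[label=(S\arabic*)]
\item $X_1^-$ has no exit. Otherwise the exit could replace the red end edge.
\item Let $xy$ be blue with $x\in X_1^-$. Suppose that $y\in X_j^-$ for some $j\ge2$ and that an edge link $f$ directly precedes $X_j$. We also allow $y=z'$ and $j=s+1$, if the last link is an edge $f$. Then $X_{j-1}^+$ has no exit if $j\ge3$, and $X_1\setminus\{x\}$ has no exit if $j=2$. Otherwise we could delete $f$ and the red end edge, and add $xy$ and the exit.
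\item If a red link joins $X_i$ to $X_{i+1}$, then no blue edge joins $X_i^+$ to $X_{i+1}^-$. Otherwise it could replace that link.
\end{enumerate}
We call $X_1$, and every bead $X_{j-1}$ as in (S2), \emph{closed}. A leak from a closed bead starts at a branch joint, so it has a token (T1).

A \emph{chord} is a blue edge that leaves $X_1$ from $X_1^-$. A chord exists: a light $X_1$ has two edges in $H^*$, at most one of them black, and for a block the last vertex is not a cut vertex of $H^*$. By (S1), every chord is an inner edge, and $z'\notin X_1$.

Moreover, $s\ge2$. If $s=1$, the chord ends at $z'$. Then $X_1$ is a block because $G$ is simple, and (S1) and (S2) make $z'$ a cut vertex of $H^*$.

\medskip\noindent\emph{Two tools.}
Assume that $P$ has no double joint, so that the beads are disjoint. Let $\sigma$ be the number of tokens other than the tokens (T1) of leaks. For a nonempty set $W$ of closed beads, we have
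\begin{equation}\label{eq:count}
\score(P)\ge|W|+1+\sigma .
\end{equation}
Indeed, at least two edges of $H^*$ leave each bead in $W$, and at least two leave their union. This gives at least $|W|+1$ distinct edges. Each of them is an inner edge, a leak with a token, or a black end edge at $z'$. The last case occurs only if $X_s$ is closed by a chord to $z'$. Then two of the edges end at $z'$ and a third leaves the union elsewhere, so there are at least $|W|+2$ edges.

Second, every chord $xy$ closes a bead $X_{j-1}$ with $j\ge3$ or yields a token counted in $\sigma$. The cases not covered by (S2) with $j\ge3$ are the following.
\begin{itemize}
\item $y$ is the last vertex of a block. This gives (T1), or (T2) if $y=z'$.
\item $y\in X_2^-$, and the link between $X_1$ and $X_2$ is black. One of these beads is a block because $G$ is simple. This gives (T3).
\item $y\in X_2^-$, and that link is red. By (S3), $x$ is the first vertex of a block. This gives (T1).
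\end{itemize}

\medskip\noindent\emph{Proof of (a).}
If there is a double joint, its two tokens and a chord give $3$. Otherwise apply the two tools to one chord.

\medskip\noindent\emph{Proof of (b).}
Suppose that $\score(P)=3$. Then exactly two beads $X_1$ and $X_i$ are closed. Each has exactly two leaving edges in $H^*$, and one of these edges is shared. If the shared edge were blue, it would be a chord that closes a third bead. So it is a black link, $i=2$, and both beads are light.

If $s=2$, the second edge of $X_2$ would end at $z'$ and be parallel to the last link. So $s\ge3$, and the chord ends at some $y\in X_3^-$. If the link from $X_2$ to $X_3$ is black, then $X_3$ is light, and $X_1X_2X_3$ is a component of $H^*$. Hence this link is red, and the second edge $h$ of $X_2$ is blue.

By (S3) and the absence of tokens, $h$ ends in $X_l^-$ with $l\ge4$, or it ends at $z'$ and the last link is an edge. In the second case put $l=s+1$. Delete the red end edge, the link before $X_3$, and the link before $X_l$ (the last link if $l=s+1$). Add the chord and $h$. We obtain a series of links from $z'$ that ends in $X_{l-1}$.

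If $X_{l-1}$ is a block, some edge of $H^*$ leaves it at a vertex other than the one where this series enters it. If $X_{l-1}$ is light, it has an edge of $H^*$ other than the chord. This edge is not an exit, since it would complete a move. So it is a fourth inner edge, a contradiction.

\medskip\noindent\emph{Proof of (c).}
Now all of the above also holds with the direction reversed. We call a bead closed if it is closed in either direction. Two edges of $H^*$ leave $U$ at distinct vertices. If all beads are closed, each of these edges has a token, because it starts at a branch joint or ends at a pole.

First suppose that $P$ has a double joint. Two double joints and a chord give $5$, so assume that there is exactly one. If all beads are closed, we count its two tokens, a chord, and the two tokens just found. If the double joint lies in neither $X_1$ nor $X_s$, these two beads contribute $3$ as in~\eqref{eq:count}.

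In the remaining case, we may assume that the double joint lies in $X_1$ and that $s\ge3$. Then $X_s$ contributes $2$. A chord of $X_1$ is a fifth item unless it ends in $X_s$. In that case it has a token (T1) there, or it closes $X_{s-1}$. If it closes $X_{s-1}$, then $s\ge4$, as some bead is not closed. Then $X_{s-1}$ and $X_s$ together contribute $3$.

Now suppose that there is no double joint and that $\score(P)\le4$. Let $W$ be the set of all closed beads. By~\eqref{eq:count}, $|W|+\sigma\le3$.

\smallskip\noindent\textbf{Case 1: $|W|=2$.}
Take one chord from each direction. Each yields a token counted in $\sigma$; here a chord to a pole yields (T2). So both yield the same token. This is a token (T3) with $s=2$, or a token (T1) on a common chord.

In the first case exactly one bead is a block. By (S1) and (S2) it has no leak, and neither does the light bead. So the edges leaving $U$ give tokens (T2), a contradiction.

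In the second case we may assume that the chord joins the last vertex of the block $X_s$ to a vertex of $X_1$ that is not a branch joint. Apply (S2) in the reverse direction. If $s\ge3$, then $X_2$ is closed, a contradiction. If $s=2$, then $X_2$ has no leak, while all leaks of $X_1$ start at its last vertex. So one of the two edges leaving $U$ gives a token (T2), again a contradiction.

\smallskip\noindent\textbf{Case 2: $W=\{X_1,X_i,X_s\}$ and $\sigma=0$.}
No inner edge meets a pole or a branch joint. Every chord of $X_1$ ends in $X_{i+1}$, and every chord of $X_s$ ends in $X_{i-1}$. The count behind~\eqref{eq:count} is tight. So $H^*$ joins the three beads in a path, and exactly one further edge leaves each end of this path.

Suppose that $X_i$ is the middle of the path. Then neither path edge is a chord, so both are black links. Hence $s=3$ and all beads are light. They have no leaks, so the edges leaving $U$ give tokens (T2), a contradiction.

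Otherwise a chord joins $X_1$ to $X_s$. Then $i=2$ and $s=3$, and $X_2$ is closed in both directions, so it has no leak. But $X_2$ is an end of the path, so its further edge ends at a pole and gives a token (T2). This is the final contradiction.
\end{proof}

\section{Credit Schemes}\label{sec:credit}

Let $H$ be frozen and $\tau\in\{2,9/4\}$. We distribute credits as follows.
\begin{itemize}
\item Every edge of $H^*$ that is not far has one credit.
\item Every blue edge gives $\tau$ credits to each end that is a branch vertex.
\item Every light vertex $v$ has $\tau(\deg^*(v)-2)$ credits.
\item Every red edge must be paid $\tau$ credits for each end that is a branch vertex.
\end{itemize}
We have $\sum_v(\deg_H(v)-\deg^*(v))=2(|H|-\opt)$. So if all payments can be made with the help of $\delta$ donated credits, then
\begin{equation}\label{eq:credit}
2\tau(|H|-\opt)\le\opt-\far+\delta .
\end{equation}

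We donate $20$ credits to each loose edge and to each chain that is not stuck. These objects can then make every payment asked of them below. In particular, a loose edge acts at each of its ends like an end edge of such a chain. These donations are negligible.

A black end edge gives its credit to its pole. Let $k(v)$ be the number of credits that $v$ receives in this way, and let $b(v)$ be the number of blue edges at $v$. Each branch vertex pays for its red home edge, if it has one, and for its tokens (T3) and (T4). It also reserves one credit per blue edge for (T1) or (T2). Light vertices pay for (T5). The \emph{balance} left at a branch vertex is:
\[
\begin{array}{lll}
\text{type of vertex}&\text{balance}&\text{since }\deg^*\ge2\\\hline
\text{joint with a red home edge}&k+(\tau-1)b-\tau&k+b\ge2\\
\text{joint with a black home edge}&k+(\tau-1)b-1&k+b\ge1\\
\text{double joint}&k+(\tau-1)b-2&k+b\ge2\\
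\text{free vertex}&k+(\tau-1)b&k+b\ge2
\end{array}
\]
Every chain $P$ now owns $\score(P)$ credits. It remains to pay for the red end edges at their poles, and to clear any negative balance.

\subsection{General Graphs (Proof of Lemma~\ref{lem:general})}

Let $\tau=2$, so that all balances are nonnegative. Call $v$ a \emph{hub} if $\deg^*(v)\ge L$. Let $w(e)=3L$ if $e$ meets a hub, and $w(e)=3L+1$ otherwise. We donate $20$ credits to each hub, and $L$ credits to each anchor that is not a hub. This is $O(n/L+Ln/K)$ in total, which is negligible.

By Lemma~\ref{lem:score}(a) and (c), every chain that is not anchored can pay for its red end edges. If it has at least one, it keeps \emph{one spare credit}. The next lemma handles the anchored chains.

\begin{lemma}\label{lem:anchor}
Let $P$ be an anchored chain with anchor $c$ and other pole $z$. After paying for a red end edge at $c$, if there is one, $P$ can collect one credit if its link at $z$ is a black edge, and two credits otherwise.
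\end{lemma}

If the link at $z$ is a red edge, these two credits pay for it. Otherwise they remain available to the chain that contains $P$. So Lemma~\ref{lem:anchor} and~\eqref{eq:credit} prove Lemma~\ref{lem:general}.

\begin{proof}
We use induction, starting with the innermost chains, and may assume that $P$ is stuck. We distinguish cases by the link at $c$.

\smallskip\noindent\textbf{Case 1: the link at $c$ is a red edge.}
By Lemma~\ref{lem:score}(a), one credit remains after paying for this edge. Suppose that we need a second one. We have it if $P$ has tokens (T5), and by Lemma~\ref{lem:score}(b) also if $P$ has no tokens. Otherwise $P$ has a token at a vertex $y$ that is an end of a block $B$ of $P$, and $c\notin B$.

If some edge of $H$ from $y$ into a block of $P$ is red, it is loose or is an end edge of a chain that is not anchored. We take its spare credit. No other chain asks for this credit, because a chain treated in this case contains no other anchored chain.

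Otherwise $k(y)\ge2$, and $k(y)\ge4$ if $y$ is a double joint of $P$. By the table, the balance of $y$ then suffices to pay for each token at $y$ in question a second time. We take this second credit. If $y$ is free, it still keeps two credits after all such requests.

\smallskip\noindent\textbf{Case 2: the link at $c$ is a black edge $ca$.}
The vertex $c$ is free, and it passes the credit of $ca$ to $P$. Suppose that we need a second credit. If $a$ is a branch joint or $\deg^*(a)\ge3$, there is a token at $a$. Otherwise let $av$ be the other edge of $H^*$ at $a$. If it is an inner edge of $P$, we use its credit.

If not, $av$ is a blue edge to a vertex outside $U\cup\{z,c\}$. Exchanging $ca$ for $av$ is a move keeping $z$, unless the weight fails to increase. So $c$ is not a hub, or $v$ is a hub. If $c$ is not a hub, it has fewer than $L$ black edges, and its donation pays.

Suppose that $v$ is a hub. Its donation covers its home edge, its tokens (T3)--(T5), a request by its own chain in Case~1, and the two credits asked of a free vertex in Case~3. Each blue edge at $v$ then brings two credits, and only one of them is reserved. The other is spent only when Case~1 pays a second time for a token (T2). This does not happen for $av$, because the chains of Case~1 contain no other anchored chain and so do not contain $a$. We take this credit.

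\smallskip\noindent\textbf{Case 3: the link at $c$ is a block $B$.}
Let $y$ be the other end of $B$. If $y$ is a double joint, it gives two tokens. If $y$ has a black home edge, it gives one token. That edge is also an inner edge, unless it is the link at $z$, and in that case one credit is enough.

So let the home edge of $y$ be red. If $B$ contains a loose edge, or a free vertex other than $c$, we take two credits from it. Otherwise, by (P3), all children of $B$ are anchored chains with poles $y$ and $c$. If one of them has a block as its link at $y$, it passes on two credits by induction.

In the remaining case, the link at $y$ of every child is an edge. Then no token (T2) is given at $y$, so $P$ can take all $b(y)$ credits that $y$ reserved. By induction, each of the $k(y)$ children with a black end edge at $y$ passes on one credit. In total, $P$ collects $k(y)+b(y)\ge2$ credits.
\end{proof}

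\subsection{Bounded Degree (Proof of Lemma~\ref{lem:bounded})}

Let $\tau=9/4$. There are at most $n/K$ anchors, so by (P4) there are at most $2d(G)$ anchored chains. We donate $20$ credits to each of them. Call a chain \emph{bad} if it is anchored or not stuck.

Split $H^*$ into maximal paths whose inner vertices have degree two in $H^*$. If $H^*$ is a cycle, cut it at one vertex. Orient each path, and give its $i$-th edge the weight $3L+(i\bmod L)$. An edge is a \emph{reset} if $i\equiv0\pmod L$, or if it is the first edge of the cut cycle. Any other edge is heavier than its predecessor. We donate one credit to each of the $O(n/L)$ resets.

By Lemma~\ref{lem:score}(a) and (c), every red end edge can be paid for and can give $1/4$ to its pole. A chain with exactly one red end edge still keeps $1/2$ after this.

Call a branch joint \emph{plain} if it has a red home edge, $k=2$, and $b=0$. A plain joint has degree two in $H^*$ and balance $-1/4$. If its degree in $H$ is at least four, it receives $1/4$ from a red end edge and is cleared. We call the plain joints of degree three \emph{deficient}.

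Every branch vertex that is not plain can give $1/4$ to each of its $k$ black end edges, and a free vertex can give $1$. To check this, let $\rho$ be the number of red end edges at a joint. By (P3), $k+\rho\ge2$, and $k+\rho\ge4$ at a double joint. The quantity $\frac34k+\frac54b+\frac14\rho$ is then at least $9/4$ at a joint that has a red home edge and is not plain. It is at least $1$ at a joint with a black home edge, and at least $2$ at a double joint.

It remains to find $1/4$ for each deficient joint. Let $y$ be a plain joint, and let $ya$ be one of its two black edges. It is loose or is an end edge of a chain $Q$. We give this edge one of three labels.

We say that $ya$ \emph{pays} $1/2$ in each of the following situations:
\begin{itemize}
\item $ya$ is loose, or $Q$ is bad, or $Q$ has a red end edge;
\item $a$ is a branch joint, or $\deg^*(a)\ge3$;
\item the other edge of $H^*$ at $a$ is an inner edge of $Q$.
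\end{itemize}
In the first situation the amount comes from a donation or from the $1/2$ kept above. Otherwise the score of $Q$ is unused, and each of its items is claimed by at most two end edges.

If none of these applies, $a$ is light and has exactly one further edge $h$ in $H^*$. If $h$ is a leak of $Q$, we call $ya$ \emph{open}. If not, $h=ay'$ is the other end edge of $Q$. If $y'$ is plain, we say that $ya$ \emph{continues} to $y'$. If $y'$ is not plain, then $ya$ \emph{pays} what $y'$ gives to $h$. This is at least $1/4$, and it is $1$ if $y'$ is free.

Now let $y$ be deficient. By (P3), each of its two black edges is loose or belongs to a child of its block. So such an edge can continue only to the other end of this block. They cannot both continue, since they would then lie on a 4-cycle that is a component of $H^*$. If one of them pays, $y$ is cleared.

Otherwise one edge at $y$ is open. Start along the other edge, and walk in $H^*$ through plain joints for as long as the edges continue. The walk stops at an edge that is open or pays.

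Suppose that it stops at an open edge. We have then found a path in $H^*$ that begins and ends with a leak, and whose inner vertices have degree two in $H^*$. In the direction of the orientation, its last edge is a leak $h$ that follows a black end edge. Exchanging these two edges is a move unless $h$ is a reset. Since the chain is stuck, $h$ is a reset. Its donation clears the at most two deficient joints whose walks give this path.

Suppose that the walk stops at an edge that pays. No other walk stops there. If the plain joint $y''$ at this edge is not deficient, $y$ takes the payment. If $y''$ is deficient, its other edge continues to the other end of its block. So the paying edge pays $1/2$ or leads to a free vertex, and it clears both $y$ and $y''$.

All balances are now nonnegative, and the donations total $O(d(G))+\negl$. The lemma follows from~\eqref{eq:credit}.\qed

\appendix
\section{From Local to Global Connectivity}\label{app}

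A \emph{split} of $G$ is a partition $V=V_1\cup Q\cup V_2$ with no edge between $V_1$ and $V_2$, such that $|Q|\le q$, $|V_i|\ge K-q$, and $G[V_i\cup Q]$ is connected for $i=1,2$.

\begin{lemma}\label{lem:repair}
Given a locally feasible $H$, in polynomial time we can find a split of $G$, or make $H$ 2VC by adding a negligible number of edges.
\end{lemma}

\begin{proof}
Add at most $n/M$ edges to make $H$ connected. For each cut vertex $c$ and each component $S$ of $H-c$, consider the edges of $G$ between $S$ and $S'=V\setminus(S\cup\{c\})$. Both sets have more than $K$ vertices.

Suppose that these edges have a minimum vertex cover $Q'$ with $|Q'|<q$. Put $Q=Q'\cup\{c\}$, $V_1=S\setminus Q$, and $V_2=S'\setminus Q$. The graphs $H[S\cup\{c\}]$ and $H[S'\cup\{c\}]$ are connected, and every vertex of $Q'$ has a neighbor on the opposite side. So this is a split.

Otherwise, by K\H onig's theorem, each such edge set contains a matching of size $q$. The tree of cut vertices and biconnected components of $H$ has at most $n/K$ leaves. It therefore consists of at most $2n/K$ paths whose inner nodes have degree two.

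Scan the cut vertices $c_1,\dots,c_r$ that are inner nodes of one such path. Let $c_i$ be the first that is still a cut vertex. Among the $q$ matching edges across $c_i$, add the one that reaches farthest along the path. This edge bypasses all of $c_i,\dots,c_r$, or the scan passes all $q$ matching ends on the far side. Over all paths we add at most $n/q+2n/K$ edges.

The remaining cut vertices have degree at least three in the tree, and these degrees sum to at most $3n/K$. That many further edges remove them.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:bounded}]
Run the local search and apply Lemma~\ref{lem:repair}. If it returns a split, let $G_i$ be $G[V_i\cup Q]$ with $Q$ made into a clique, and solve $G_1$ and $G_2$ recursively.

Since $G$ is 2VC, $|Q|\ge2$. The set $H^*(V_i)$, together with a cycle on $Q$ (an edge if $|Q|=2$), is a 2VC spanning subgraph of $G_i$. So $G_i$ is 2VC, and
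\[
\opt(G_1)+\opt(G_2)\le\opt(G)+2q .
\]

To combine the two solutions, discard the edges that are not in $G$. After deleting any one vertex, every remaining vertex still has a path to $Q$. Add at most $q$ edges on each side to make that side connected. Now no vertex of $V_i$ is a cut vertex, because the other side connects $Q$. Deleting a vertex of $Q$ leaves at most $q$ components, so $q^2$ further edges make the solution 2VC.

Let $n_i=|V_i|+|Q|$. Then $(n_1-q)+(n_2-q)\le n-q$ and $n_i\ge K-q$. Hence the whole recursion makes $t\le n/(K-2q)$ splits, and it runs in polynomial time. The final instances have at most $n+qt\le2n$ vertices in total. The splits cost $O(q^2t)$ edges, which is negligible. Apply the first bound of Lemma~\ref{lem:local} to every final instance that is not solved by enumeration. We obtain a solution of size at most $\frac65\opt+\negl$. As $\opt\ge n$, this proves Theorem~\ref{thm:main}.

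Now let $G$ have maximum degree at most $\Delta$. An edge is passed to both subinstances only if it lies inside $Q$. So the final instances contain $O(q^2t)$ added clique edges in total. Their values $d(\cdot)$ therefore sum to $O(\Delta n/K+q^2t)$, which is negligible. The second bound of Lemma~\ref{lem:local} proves Theorem~\ref{thm:bounded}.
\end{proof}

\begin{thebibliography}{BGG+25}\small
\bibitem[BFS16]{BFS16} S. Boyd, Y. Fu, and Y. Sun. A 5/4-approximation for subcubic 2EC using circulations and obliged edges. \emph{Discrete Appl. Math.}, 2016.
\bibitem[BGG+25]{BGG25} M. Bosch-Calvo, M. Garg, F. Grandoni, F. Hommelsheim, A. Jabal Ameli, and A. Lindermayr. A 5/4-approximation for two-edge connectivity. STOC 2025.
\bibitem[BGJ23]{BGJ23} M. Bosch-Calvo, F. Grandoni, and A. Jabal Ameli. A 4/3 approximation for 2-vertex-connectivity. ICALP 2023.
\bibitem[BGJ26]{BGJ26} M. Bosch-Calvo, F. Grandoni, and A. Jabal Ameli. A PTAS for triangle-free 2-matching. \emph{Math. Program.}, 2026.
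\bibitem[BK06]{BK06} P. Berman and M. Karpinski. 8/7-approximation algorithm for (1,2)-TSP. SODA 2006.
\bibitem[CL99]{CL99} A. Czumaj and A. Lingas. On approximability of the minimum-cost $k$-connected spanning subgraph problem. SODA 1999.
\bibitem[CP80]{CP80} G. Cornu\'ejols and W. Pulleyblank. A matching problem with side conditions. \emph{Discrete Math.}, 1980.
\bibitem[CT00]{CT00} J. Cheriyan and R. Thurimella. Approximating minimum-size $k$-connected spanning subgraphs via matching. \emph{SIAM J. Comput.}, 2000.
\bibitem[DT96]{DT96} G. Di Battista and R. Tamassia. On-line maintenance of triconnected components with SPQR-trees. \emph{Algorithmica}, 1996.
\bibitem[GVS93]{GVS93} N. Garg, S. Vempala, and A. Singla. Improved approximation algorithms for biconnected subgraphs via better lower bounding techniques. SODA 1993.
\bibitem[HLL26]{HLL26} F. Hommelsheim, A. Lindermayr, and Z. Liu. A better-than-5/4-approximation for two-edge connectivity. SODA 2026. arXiv:2509.19655.
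\bibitem[HV17]{HV17} K. Heeger and J. Vygen. Two-connected spanning subgraphs with at most $\frac{10}{7}$OPT edges. \emph{SIAM J. Discrete Math.}, 2017.
\bibitem[Jab26]{Jab26} A. Jabal Ameli. Improved approximations for two-edge-connected and two-vertex-connected spanning subgraphs. Preprint, 2026, as cited in~\cite{NT26}.
\bibitem[JKN26]{JKN26} A. Jabal Ameli, Y. Kobayashi, and T. Noguchi. An approximation algorithm for 2-vertex-connectivity via cycle-restricted 2-edge-covers. arXiv:2605.10058, 2026.
\bibitem[KV94]{KV94} S. Khuller and U. Vishkin. Biconnectivity approximations and graph carvings. \emph{J. ACM}, 1994.
\bibitem[Leg17]{Leg17} P. Legault. An upper bound of $7n/6$ for the minimum size 2EC on cubic 3-edge connected graphs. arXiv:1706.01609, 2017.
\bibitem[NT26]{NT26} T. Noguchi and T. Terao. A simple PTAS for square-free 2-matching. arXiv:2612.02081, 2026.
\bibitem[P\'os76]{Pos76} L. P\'osa. Hamiltonian circuits in random graphs. \emph{Discrete Math.}, 1976.
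\bibitem[SV14]{SV14} A. Seb\H o and J. Vygen. Shorter tours by nicer ears. \emph{Combinatorica}, 2014.
\bibitem[Tut66]{Tut66} W. T. Tutte. \emph{Connectivity in Graphs}. University of Toronto Press, 1966.
\end{thebibliography}

\end{document}
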